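\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ol}{\overline}
\newcommand{\lras}{\,\longrightarrow\,}
\newcommand{\ms}{\mathscr}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\inv}{^{-1}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title[Twistor spaces and their fundamental divisors]
{Classification of some twistor spaces by their fundamental divisors}
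\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of self-dual conformal classes of positive scalar
curvature on $n\CP^2$ is shown to be connected for $n=3$ and $n=4$.
This is derived from a Torelli theorem which holds for every $n$.
A twistor space with a real irreducible fundamental divisor of generic
kind is determined by this rational surface together with the areas of
$n$ curves on it, and all such surfaces and all possible areas occur.
It is also proved that any twistor space of positive type on $n\CP^2$
with an irreducible fundamental divisor is unobstructed, as predicted
by a conjecture of Singer, and is a deformation of a LeBrun twistor space.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact oriented 4-manifold with a self-dual conformal class.
Its {\em twistor space} $Z$ is a complex threefold with a real structure
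$\sigma$, fibered over $M$ by real rational curves called the twistor
lines \cite{AHS}. We say that the conformal class, or $Z$, is
{\em of positive type} if the class contains a metric of positive scalar
curvature. The line bundle $K_Z\inv$ has a natural square root $F$, and
members of $|F|$ are called {\em fundamental divisors}.
We write $\ms M_n$ for the space of self-dual conformal classes of
positive type on the connected sum $n\CP^2$, modulo diffeomorphisms.

A basic problem is to describe $\ms M_n$, and first of all to decide
whether it is connected. Poon \cite{P86} showed that $\ms M_1$ is a point
and $\ms M_2$ is an interval. For $n=3$, the possible algebraic forms of
$Z$ were found by Poon \cite{P92} and Kreu\ss ler--Kurke \cite{KK92},
and Honda \cite{H04} determined the part of $\ms M_3$ consisting of
metrics with a Killing field and proved that it is connected.
For $n\ge 4$ there are the explicit metrics of LeBrun \cite{LB91} and
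Joyce \cite{J95}, the gluing construction of Donaldson--Friedman
\cite{DF89}, and structure theorems for twistor spaces which have a torus
action \cite{F00} or are Moishezon \cite{H11,H18}.
But a general twistor space on $4\CP^2$ has neither property.
As far as we know, the connectedness of $\ms M_n$ has been open for every
$n\ge 3$. Even the local structure of $\ms M_n$ is not known in general.
A conjecture attributed to Singer says that $H^2(Z,\Theta_Z)=0$ whenever
$Z$ is of positive type. Gover--Gursky \cite{GG} proved this under a lower
bound for the Yamabe constant, which on $n\CP^2$ is automatic if $n\le 4$.

Our starting point is the method of Honda \cite{H15}.
He first constructs a rational surface $S$, then realizes it as a
fundamental divisor by deforming a known pair $(Z_0,S_0)$ with
$H^2(\Theta_{Z_0}(-S_0))=0$, and reads off the geometry of $Z$ from $S$.
(Deformations of such pairs go back to Campana \cite{C91}.)
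He also finds, in his examples, that exactly $n$ parameters remain when
$S$ is fixed. The method is local, and reaches only twistor spaces near
the known ones. We will make it global.

In this article we prove that {\em the spaces $\ms M_3$ and $\ms M_4$ are
connected, and that for any $n$, every twistor space of positive type on
$n\CP^2$ having an irreducible fundamental divisor satisfies
$H^2(\Theta_Z)=0$ and can be deformed to a LeBrun twistor space}
(Theorem \ref{thm:2}).
This rests on a Torelli theorem (Theorem \ref{thm:1}).
A real irreducible fundamental divisor $S$ is a conic bundle, and it is cut
into two halves by the twistor lines lying on it.
Each half carries a complete scalar-flat K\"ahler metric \cite{Pon92}.
Honda's $n$ parameters turn out to be the areas of $n$ exceptional curves
for this metric. Suppose that each singular fiber of $S$ has two
components. Then {\em the surface $S$ and the $n$ areas determine $Z$, and
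they can be prescribed arbitrarily}, subject only to the positivity of the
areas of the fiber components.
For $n\ge5$ we say nothing about twistor spaces without an irreducible
fundamental divisor, so the connectedness of $\ms M_n$ and Singer's
conjecture remain open there.

The proof is by a continuity method, in the spirit of
\cite{LS93,CLW,HV}. Openness follows from the vanishing of
$H^2(\Theta_Z(-S))$, for which we use a theorem of Eastwood--Singer
\cite{ES93}. The main work is closedness, because for $n\ge4$ the
Gauss--Bonnet formula gives no lower bound for the Yamabe constant.
We obtain such a bound from the K\"ahler geometry of the half of $S$.
We use the convexity of the K-energy \cite{BB}, tested at unit distance
as in \cite{DR}, then plurisubharmonic envelopes in the manner of
\cite{GL}, and finally the estimates of Chen--Cheng \cite{CC}.
Two additional devices deal with non-compactness. A K\"ahler metric of
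positive scalar curvature serves as a barrier, and the half of $S$ is closed
up over arithmetic Riemann surfaces, whose spectral gap keeps all
constants uniform.

\section{Construction of rational surfaces and of some K\"ahler metrics}
\label{s:S}

In this section we introduce the rational surfaces which will be
fundamental divisors, and put a K\"ahler metric of positive scalar
curvature on a half of each of them.

On $Q=\CP^1\times\CP^1$ we take coordinates $(z,w)$ and the real structure
$\sigma(z,w)=(1/\ol z,-1/\ol w)$. Let $\DD=\{|z|<1\}$.
The 6-dimensional group $\ms G={\rm Aut}(\DD)\times SO(3)$ acts on $Q$ and
commutes with $\sigma$. For $n\ge1$ we put
$$
\ms P_n=\big\{p=(z_i,w_i,a_i)_{1\le i\le n}\in
(\DD\times\CP^1\times(0,4\pi))^n \;\big|\; z_i\ne z_j \text{ for } i\neq j\big\}.
$$
This is a connected manifold of dimension $5n$. For $p\in\ms P_n$ we write:
\begin{itemize}
\item $S_p$ for the blowup of $Q$ at the points $(z_i,w_i)$ and their
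conjugates,
\item $X_p$ for the open subset $\{|z|<1\}$ of $S_p$, called the {\em half},
\item $E_i\subset X_p$ for the exceptional curve over $(z_i,w_i)$.
\end{itemize}

Let $\om_H$ be the complete metric of curvature $-1$ on $\DD$, let $\om_S$
be the round metric of curvature $1$ on $\CP^1$, and put
$\om_P=\om_H+\om_S$ and $y=1-|z|^2$.
A tensor is said to be $O(y^\delta)$ if, outside a compact set, it and each
of its covariant derivatives for $\om_P$ are bounded by a constant times
$y^\delta$. Note that $y^{3/4}$ is square integrable.
A K\"ahler form $\om$ on $X_p$ is called {\em admissible} if
$$
\om-\om_P=O(y)\quad\text{and}\quad \int_{E_i}\om=a_i\quad(1\le i\le n).
$$
We write $s(\om)=\tr_\om\Ric(\om)$ for half the scalar curvature.
Thus $s(\om_P)=0$.

\begin{lemma}\label{lemma:X}
Let $X$ be obtained from $\DD\times\CP^1$ by finitely many blowups.
\begin{enumerate}
\item[\em (i)] A holomorphic vector field on $X$ whose $\om_P$-norm tends to
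zero at infinity vanishes.
\item[\em (ii)] If $\alpha=O(y)$ is a closed real $(1,1)$-form whose integral
over each compact curve is zero, then $\alpha=\dd u$ with $u=O(y^{3/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
A holomorphic vector field descends to $\DD\times\CP^1$, where it is given by
a holomorphic map $\DD\to\CC\,\partial_z\oplus\mathfrak{sl}_2(\CC)$.
So (i) follows from the maximum principle.

For (ii), compact curves generate $H_2(X)$ and $H^1(X,\ms O)=0$.
Hence $\alpha=\dd u'$ for some $u'$.
Write $u'=u_1+b(z)$ with $b$ smooth on $\DD$, where $u_1$ has mean zero on
each fiber near infinity. There $u_1$ is obtained from the restriction of
$\alpha$ to the fibers by the Green operator of $\om_S$, so $u_1=O(y)$.
Therefore $\dd b=O(y)$. The hyperbolic Laplacian of $y^{3/4}$ is at most
$-\frac3{16}y^{3/4}$. Using this barrier and Schauder estimates we find
$b_1=O(y^{3/4})$ with $\dd b_1=\dd b$, and we put $u=u_1+b_1$.
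\end{proof}

Fix a closed real $(1,1)$-form $\theta_p$ on $X_p$ which equals $\om_P$ outside a
compact set and has integral $a_i$ over $E_i$. By the lemma, any admissible
form is
\begin{align}\label{pot}
\theta_p+\dd u,\quad u=O(y^{3/4}).
\end{align}
For $p'$ near $p$ we identify $X_{p'}$ with $X_p$ by diffeomorphisms which are
the identity outside a fixed compact set, in such a way that the complex
structure and $\theta_{p'}$ depend smoothly on $p'$.

\begin{proposition}\label{prop:barrier}
For any $p\in\ms P_n$ there is an admissible form $\om_{0,p}$ with
$s(\om_{0,p})>0$. It extends to a smooth family of such forms $\om_{0,p'}$,
for $p'$ near $p$, which is constant outside a compact set.
\end{proposition}

\begin{proof}
We begin with a local model. Let $S^1$ act on the product of flat $\CC^2$ and
$(\CP^1,\om_S)$ by $(\xi,\eta,v)\mapsto(t\xi,t\inv\eta,t\inv v)$.
Put $h=(|v|^2-1)/(|v|^2+1)$, and for $|b|<1$ take the K\"ahler quotient at
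the level $(|\xi|^2-|\eta|^2)/2=h-b$.
The functions $z=\xi\eta$ and $w=\xi v$ identify the quotient with the blowup of
$\CC\times\CP^1$ at $(0,0)$. The exceptional curve $\{\xi=0\}$ has area
$2\pi(1+b)$. Put
$$
\rho=\sqrt{|z|^2+(h-b)^2},\quad c=\frac{h-b}\rho,\quad
\vartheta=\frac{1-h^2}2,\quad T=\vartheta+\rho.
$$
The remaining circle action has moment map $h$, and the quotient metric has
the form $We^u|dz|^2+Wdh^2+W\inv(\text{connection form})^2$ with
$W=1/(2\vartheta)+1/(2\rho)$ and $We^u=1/(2\rho)$.
So $e^u=\vartheta/T$. By \cite{LB91} the scalar curvature is
$-(4u_{z\ol z}+(e^u)_{hh})/(We^u)$, which equals
$$
\frac{2\rho}{T^3}\Big\{T\rho+2\vartheta+\frac{2\vartheta^2}{\rho}
+2\rho(h^2-hc+c^2)+2\vartheta hc\Big\}.
$$
Since $h^2-hc+c^2\ge\frac34h^2$ and $|c|\le1$, this is at least
$2(T\rho^2+\vartheta^2)/T^3$. Hence it is positive everywhere.

Pull back this metric by $(z,w)\mapsto(z/\epsilon,w/\sqrt\epsilon)$, and call
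the result $\om^\epsilon$. On $\{z\neq0\}$ it has the potential
$$
\min_{\tau>0}\Big\{\frac{\tau+|z|^2/\tau}{2\epsilon}
+2\log(\tau+|w|^2)+(b-1)\log\tau\Big\}.
$$
The implicit function theorem at $\tau=|z|$ gives
\begin{align}\label{model}
\om^\epsilon=\epsilon\inv\dd|z|+2\,\dd\log(|z|+|w|^2)+\dd f^\epsilon,
\end{align}
where $f^\epsilon\to0$ smoothly on compact subsets of $\CC^*\times\CP^1$ as
$\epsilon\to0$.

Now take disjoint discs $D_i=\{|z-z_i|\le3\delta\}$ in $\DD$.
Over $D_i$ we rotate $w$ so that $w_i=0$, and use the model centered at $z_i$
with $2\pi(1+b)=a_i$. We choose:
\begin{itemize}
\item a closed form $\alpha$, equal to $\om_S$ outside the discs and to
$2\,\dd\log(m_i(z)+|w|^2)$ over $D_i\setminus\{z_i\}$, where $m_i>0$ is
$|z-z_i|$ for $|z-z_i|\le2\delta$ and is $1$ near $\partial D_i$,
\item a metric $\kappa$ on $\DD\setminus\{z_1,\dots,z_n\}$, equal to $\om_H$
outside the discs and to $\dd|z-z_i|$ for $|z-z_i|\le2\delta$,
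\item a smooth superharmonic function $\lambda$ on $\ol\DD$, equal to $1$ on
the discs and to $0$ on $\partial\DD$,
\item cutoff functions $\chi_i(z)$, equal to $1$ for $|z-z_i|\le\delta$ and to
$0$ for $|z-z_i|\ge2\delta$.
\end{itemize}
We put $\om_{0,p}=\alpha+\epsilon^{-\lambda}\kappa+\sum_i\dd(\chi_if_i^\epsilon)$.
For $|z-z_i|\le\delta$ this is \eqref{model}, so it extends to $X_p$.
For $\delta\le|z-z_i|\le3\delta$ it is positive when $\epsilon$ is small.
There its Ricci form converges as $\epsilon\to0$, and the inverse metric converges to
that of the round fibers, so $s\to1$.
Outside the discs it is the product of $\om_S$ and $e^{2u}\om_H$, where
$u=\frac12\lambda|\log\epsilon|$ is positive, superharmonic and $O(y)$.
The latter factor has curvature at least $-e^{-2u}>-1$.
So $\om_{0,p}$ is admissible and $s>0$ for small $\epsilon$.
For the last assertion, write $\om_{0,p}$ as in \eqref{pot} and use the same
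potential for $p'$.
\end{proof}

\section{Scalar-flat K\"ahler metrics on the half of the rational surface}
\label{s:K}

The goal of this section is the following

\begin{proposition}\label{prop:K}
\begin{enumerate}
\item[\em (i)] The surface $X_p$ has at most one admissible scalar-flat
K\"ahler form.
\item[\em (ii)] Suppose $p_k\to p$ in $\ms P_n$, and let $\om_k$ be an admissible
scalar-flat K\"ahler form on $X_{p_k}$. Then
$C\inv\om_{0,p_k}\le\om_k\le C\om_{0,p_k}$ with $C$ independent of large $k$.
A subsequence converges smoothly on compact sets to a K\"ahler form
$\om_\infty$ on $X_p$ such that $|\om_\infty-\om_P|\to0$ at infinity.
\end{enumerate}
\end{proposition}

We treat the two assertions together. In each case we have a sequence of pairs
$(\om_0,\om)$ of admissible forms with $s(\om_0)\ge0$ and $s(\om)=0$.
In (i) it is a constant sequence of two scalar-flat forms, and in (ii) it is
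$(\om_{0,p_k},\om_k)$. We mostly omit the index $k$ and assume that it is large.
Constants $c,C>0$ never depend on $k$.

\subsection{Passage to compact surfaces}
Let $\Gamma$ be the group of units of norm one in a maximal order of the
quaternion algebra over $\mathbb Q$ ramified at $2$ and $3$.
For a prime $m>5$, the principal congruence subgroup $\Gamma(m)$ gives a compact
hyperbolic surface $\Sigma_m=\DD/\Gamma(m)$, whose injectivity radius tends to
infinity with $m$. We have $\Gamma(m)/\Gamma(5m)\simeq SL_2(\mathbb F_5)$.
By Selberg \cite{Se} and Jacquet--Langlands \cite{JL}, the first positive
eigenvalue of $\Sigma_{5m}=\DD/\Gamma(5m)$ is at least $3/16$.
Let $SL_2(\mathbb F_5)$ act on $\CP^1$ through the icosahedral group, and put
$$
Y^0=(\Sigma_{5m}\times\CP^1)/SL_2(\mathbb F_5).
$$
The form $\om_P$ descends to $Y^0$.

Let $X(R)\subset X_{p_k}$ be the part over the hyperbolic disc of radius $R$
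about $0$. Write $\om_0$ and $\om$ as in \eqref{pot}, and multiply their
potentials by a cutoff function which is $1$ on $X(R)$ and $0$ outside $X(R+1)$.
If $R$ and then $m$ are large, the resulting forms extend by $\om_P$ to
cohomologous K\"ahler forms on the blowup $Y$ of $Y^0$ at the $n$ points.
We denote them again by $\om_0$ and $\om=\om_0+\dd\vp$.
Write $s(\om_0)=s_+-s_-$ for the decomposition into positive and negative parts,
and put $[u]=\|u\|_{L^2}+\|u\|_{L^\infty}$.
As $y^{3/4}\in L^2$, we can choose $R=R_k\to\infty$ and $m=m_k\to\infty$ so that:
\begin{itemize}
\item[(a)] The surfaces $(Y,\om_0)$ have uniformly bounded geometry, and
converge to $X_p$ on compact sets. In particular their volumes tend to infinity.
\item[(b)] $[s(\om)]\to0$ and $[s_-]\to0$. The norm $[s_+]$ is bounded, and the
contribution to it from outside $X(R')$ is uniformly small for large $R'$.
In case (i), $[s_+]\to0$.
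\item[(c)] Outside $X(R_k-2)$, both the original and the new $\om$ differ from
$\om_P$ by at most $1/k$.
\end{itemize}
In the rest of this section, integrals are over $Y$. Volumes, means, the
$L^2$-norm $\|\cdot\|$ and $\Delta=\tr\dd$ refer to $\om_0$ unless otherwise
indicated.

\begin{lemma}\label{lemma:gap}
We have $\|u\|\le C\|\partial u\|$ for functions $u$ of mean zero on $Y$, and
$\|V\|\le C\|\bar\partial V\|$ for vector fields $V$ of type $(1,0)$.
\end{lemma}

\begin{proof}
Both inequalities hold on $Y^0$, as we see by lifting to
$\Sigma_{5m}\times\CP^1$. For functions this is the bound $3/16$.
For vector fields, the tangent bundle of $\Sigma_{5m}$ has constant negative
curvature. So by separation of variables, $\bar\partial^*\bar\partial$ has a
uniform spectral gap and its kernel is $\mathfrak{sl}_2(\CC)$.
A lifted field is orthogonal to this kernel, since the icosahedral group has no
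invariants in it.

Let $\chi$ be a fixed cutoff function, equal to $1$ near the singular fibers and
supported in some $X(R')$. The first inequality on $Y$ follows from the
Poincar\'e inequality on $X(R')$ and the inequality on $Y^0$ for
$(1-\chi)(u-u')$, where $u'$ is the mean over $X(R')$.
If the second one failed, we would have $\|V_k\|=1$ and
$\|\bar\partial V_k\|\to0$ along a subsequence.
By elliptic estimates we may assume that $V_k$ converges in $L^2_{\rm loc}$ to a
holomorphic $L^2$ vector field on $X_p$. This tends to zero at infinity, so it
vanishes by Lemma \ref{lemma:X}.
Then $(1-\chi)V_k$ violates the inequality on $Y^0$.
\end{proof}

Let $\ms H$ be the set of $\om_0$-plurisubharmonic functions $\psi$ on $Y$ for
which $\om_\psi=\om_0+\dd\psi$ is bounded. We put
\begin{gather*}
I(\psi)=\int\psi\,(\om_0^2-\om_\psi^2)
=\int i\partial\psi\wedge\bar\partial\psi\wedge(\om_0+\om_\psi),\qquad
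H(\psi)=\int\log\frac{\om_\psi^2}{\om_0^2}\;\om_\psi^2,\\
\ms R(\psi)=\int i\partial\psi\wedge\bar\partial\psi\wedge\Ric(\om_0),\qquad
\ms N(\psi)=H(\psi)+\ms R(\psi).
\end{gather*}
These are unchanged by adding constants to $\psi$, and
$|\ms R(\psi)|\le C\|\partial\psi\|^2\le 2CI(\psi)$.
For any bounded function $u$, Young's inequality gives
\begin{align}\label{young}
\int u\,(\om_\psi^2-\om_0^2)\le H(\psi)+\int(e^u-1-u)\,\om_0^2 .
\end{align}

\begin{lemma}\label{lemma:exp}
Given $A,K>0$, there is $C$ with the following property.
If $\psi\in\ms H$ has mean zero and $I(\psi)\le A$, then $\psi\le C$, and for any
function $u$,
\begin{align}\label{exp}
\int|u|^je^{K|\psi|}\om_0^2\le C(\|u\|+\|\partial u\|)^j\qquad(j=2,3).
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:gap}, $\|\psi\|\le C$, so $\psi\le C$ by the sub-mean value
inequality. Cover $Y$ by coordinate balls $B$ of uniform size with bounded
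overlap. It suffices to bound $\int_Be^{4K|\psi|}$. Indeed \eqref{exp} then
follows from H\"older's inequality and the embedding $W^{1,2}(B)\subset L^4(B)$,
by summing over the balls.

Suppose that these integrals are unbounded for a sequence $\psi_l$.
In the coordinates $\zeta$ of the balls, the functions $\psi_l+C|\zeta|^2$ are
plurisubharmonic, and we may assume that they converge in $L^1$ on a larger ball.
By Skoda's integrability theorem and the semicontinuity theorem of \cite{DK},
the limit has a positive Lelong number at some point, say $\zeta=0$.
Let $\chi$ be a cutoff function near $0$ and put
$v_\epsilon=c\chi\log(|\zeta|^2+\epsilon)\le 0$. For a small fixed $c$ we have
$v_\epsilon\in\ms H$ for all small $\epsilon$. Moreover, by Hartogs' lemma,
$\psi_l\le v_\epsilon+C$ on the support of $\chi$ for large $l$, with $C$
independent of $\epsilon$.
The functional
$\ms E(\psi)=\frac13\int\psi(\om_0^2+\om_0\wedge\om_\psi+\om_\psi^2)$ is concave,
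with derivative $\om_\psi^2$. Hence
$$
-A\le\int\psi_l\,\om_{\psi_l}^2\le\ms E(\psi_l)
\le\ms E(v_\epsilon)+\int(\psi_l-v_\epsilon)\,\om_{v_\epsilon}^2
\le\ms E(v_\epsilon)+C.
$$
In the last step, the integral outside the support of $\chi$ is bounded because
$\psi_l$ has mean zero. But $\ms E(v_\epsilon)\to-\infty$ as $\epsilon\to0$,
uniformly in $l$. This is a contradiction.
\end{proof}

Next we show that $\ms N$ has a strict local minimum at $0$, uniformly in $k$.

\begin{lemma}\label{lemma:min}
There is $r>0$ such that $I(\psi)+H(\psi)\le C\ms N(\psi)$ for all
$\psi\in\ms H$ with $I(\psi)\le r$.
\end{lemma}

\begin{proof}
By the Bochner formula, Lemma \ref{lemma:gap} and (b), a real function $u$
satisfies
\begin{align}\label{Q}
\frac12\|\Delta u\|^2+\ms R(u)
=\frac12\|\bar\partial\,{\rm grad}^{1,0}u\|^2
+\frac12\int s(\om_0)|\partial u|^2\om_0^2\ge c\|\partial u\|^2 .
\end{align}
Let $\psi$ have mean zero and $I(\psi)\le1$, and put $x=\|\partial\psi\|$.
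For a constant $K$ to be chosen, write $\psi=\psi'+\psi''$, where $\psi'$ is the
part belonging to the eigenvalues $\le2K$ of $-\Delta$.
Local elliptic estimates give $\|\psi'\|_{C^4}\le C_Kx$.
We apply \eqref{young} to $u=\Delta\psi'$. Since
$\int u(\dd\psi)^2=-\int i\partial\psi\wedge\bar\partial\psi\wedge\dd u$, we get
\begin{align}\label{low}
H(\psi)\ge\tfrac12\|\Delta\psi'\|^2-C_Kx^3 .
\end{align}
Next we take $u=-K\psi''$. As $\psi''$ is orthogonal to $\Delta\psi'$,
\begin{align*}
-\int\psi''(\om_\psi^2-\om_0^2)
&=\int i\partial\psi''\wedge\bar\partial\psi''\wedge(\om_0+\om_\psi)
+\int i\partial\psi''\wedge\bar\partial\psi\wedge\dd\psi'\\
&\ge\tfrac12\|\partial\psi''\|^2-C_Kx^3 .
\end{align*}
By \eqref{exp} and $|\psi''|\le|\psi|+C_K$, the last integral in \eqref{young} is
at most $\frac12K^2\|\psi''\|^2+C_Kx^3$.
Also $2K\|\psi''\|^2\le\|\partial\psi''\|^2$. Therefore
\begin{align}\label{high}
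H(\psi)\ge\tfrac K4\|\partial\psi''\|^2-C_Kx^3 .
\end{align}
Add \eqref{low} and \eqref{high} with weights $1-\eta$ and $\eta$, and use
\eqref{Q} for $\psi'$. This gives
$$
\ms N(\psi)\ge(c-C\eta)\|\partial\psi'\|^2
+\big(\tfrac{\eta K}4-C\big)\|\partial\psi''\|^2
-C\|\partial\psi'\|\,\|\partial\psi''\|-C_Kx^3 .
$$
We choose $\eta$ small, then $K$ large, and then $r$ small, and obtain
$x^2\le C\ms N(\psi)$. Hence $H\le\ms N+Cx^2\le C\ms N$.
Finally \eqref{young} for $u=-\psi$ and \eqref{exp} give $I\le H+Cx^2$.
\end{proof}

\subsection{Uniqueness and a bound for the entropy}
We recall some facts on geodesics. By Chen \cite{Ch}, the potentials $0$ and
$\vp$ are joined by a weak geodesic $\vp_t\in\ms H$, $0\le t\le1$, which is $C^1$,
is convex in $t$, and has bounded Laplacian. The functional
$$
\ms K(\psi)=\ms N(\psi)-\int s(\om_0)\,\psi\,\om_0^2
$$
differs from the K-energy by a multiple of $\ms E$, and $\ms E(\vp_t)$ is affine.
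So by Berman--Berndtsson \cite{BB}, $\ms K(\vp_t)$ is convex, and
\begin{align}\label{slope}
\ms K(\vp)\le-\int s(\om)\,\dot\vp_1\,\om^2 .
\end{align}
Put $\Upsilon(x)=\sqrt{1+x^2}-1$ and
$|u|_\psi=\inf\{\lambda>0\mid\int\Upsilon(u/\lambda)\,\om_\psi^2\le1\}$.
By Darvas \cite{D15}, \cite[\S3]{D19}, the speed $d=|\dot\vp_t|_{\vp_t}$ is
constant, and
\begin{align}\label{darvas}
td\le|\vp_t|_0+|\vp_t|_{\vp_t}\le Ctd,
\end{align}
where $C$ depends only on the dimension. (He uses probability measures. His norm
for the Young function proportional to $\Upsilon(\lambda x)$, where
$\Upsilon(\lambda)=1/\Vol Y$, is $\lambda$ times ours.)
Adding a constant $c$ to $\vp$ adds $ct$ to $\vp_t$. We normalize $\vp$ so that
$d$ is minimal. Then the first inequality of \eqref{darvas} remains true when any
constant is added to $\vp_t$.
Note also that $|\int uv\,\om_0^2|\le C|u|_0[v]$, and similarly for $\om$.

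\begin{lemma}\label{lemma:ent}
We have $I(\vp)+H(\vp)\le C$. In case {\rm (i)} we have $I(\vp)\to0$.
\end{lemma}

\begin{proof}
The function $\ms K(\vp_t)+\int s_+\vp_t\,\om_0^2=\ms N(\vp_t)+\int s_-\vp_t\,\om_0^2$
is convex, because $s_+\ge0$, and it vanishes at $t=0$.
So \eqref{slope}, \eqref{darvas} and (b) give
\begin{align}\label{key}
\ms N(\vp_t)\le t\Big(\int s_+\vp\,\om_0^2+\delta_kd\Big),\qquad\delta_k\to0 .
\end{align}

Suppose that $d\to\infty$ along a subsequence. By \eqref{darvas} we may assume
that $\vp/d$ converges in $L^1_{\rm loc}$ to a function $v$ on $X_p$ with
$\int\Upsilon(v)<\infty$. This function is plurisubharmonic.
Hence $\limsup v\le0$ at infinity, and so $v\le0$.
By (b) this implies $\limsup d\inv\int s_+\vp\,\om_0^2\le0$.
Thus \eqref{key} shows that $\ms N(\vp_t)\le o(1)$, uniformly for $t\le1/d$.
Now $I(\vp_t)$ is continuous and vanishes at $t=0$, so by Lemma \ref{lemma:min}
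it cannot reach $r$ on this interval.
Let $\psi$ be $\vp_{1/d}$ minus its mean. The same lemma gives
$I(\psi)+H(\psi)\to0$. For any fixed $K$, we get from \eqref{young} and
\eqref{exp}
$$
\int\Upsilon(K\psi)\,(\om_0^2+\om_\psi^2)\le H(\psi)+C_KI(\psi)\lras0 .
$$
Hence $|\psi|_0+|\psi|_\psi\to0$. But this sum is at least $1$ by
\eqref{darvas}. Therefore $d$ is bounded.

It follows that $\ms N(\vp)$ and $\int\Upsilon(\vp)(\om_0^2+\om^2)$ are bounded
above. In the integral defining $I(\vp)$, the part over $\{|\vp|>1\}$ is thus
bounded. To the other part we apply \eqref{young} with
$u=-K\vp\,1_{\{|\vp|\le1\}}$. This gives $I(\vp)\le H(\vp)/K+C_K$.
Since $H\le\ms N+CI$, the first assertion follows on taking $K$ large.

In case (i), the right-hand side of \eqref{key} tends to zero uniformly for
$t\le1$. So Lemma \ref{lemma:min} gives $I(\vp)\to0$ as before.
\end{proof}

In case (i), $\partial\vp$ is independent of large $k$ on each compact subset of
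$X_p$. So it vanishes, and this proves Proposition \ref{prop:K} (i).

\subsection{Pointwise estimates}
We now normalize $\vp$ to have mean zero, so that $\|\vp\|\le C$ and $\vp\le C$.
Put $f=\log(\om^2/\om_0^2)$. Then
\begin{align}\label{feq}
\Delta_\om f=\tr_\om\Ric(\om_0)-s(\om).
\end{align}

\begin{lemma}\label{lemma:C0}
We have $|\vp|+|f|\le C$.
\end{lemma}

\begin{proof}
Fix $\lambda$ with $|\Ric(\om_0)|\le\lambda-1$ and put $G=f-\lambda\vp$.
Then $\Delta_\om G\ge-C$ by \eqref{feq}. The set $U=\{G>1\}\cup\{\vp<-1\}$ has
bounded volume for $\om_0$ and for $\om$, since $H(\vp)$ and $\|\vp\|$ are bounded.
Let $G_1$ be the composition of $G$ with a smooth convex function which vanishes on
$(-\infty,1]$ and equals $x-2$ for $x\ge3$.
Let $\psi$ be the largest $\om_0$-plurisubharmonic function below $\vp-G_1$.
By \cite{Be}, $\psi\in\ms H$, the measure $\om_\psi^2$ is supported on the contact
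set $\{\psi=\vp-G_1\}$, and $\om_\psi=\om-\dd G_1$ almost everywhere on this set.
Taking the trace with respect to $\om$, we obtain from the inequality of
arithmetic and geometric means
\begin{align}\label{env}
\om_\psi^2\le(1+C1_U)\,\om^2 .
\end{align}
The two measures $\om_\psi^2$ and $\om^2$ have the same mass, so
$\int|\om_\psi^2-\om^2|\le C$.
The function $e(x)=x\log x-x+1$ satisfies $e(x)\le C'e(x')+C'|x-x'|$ for
$0\le x\le Cx'$. Hence $H(\psi)\le C$.

Let $\psi_0$ be $\psi$ minus its mean, and put $\epsilon=1/(1+\sqrt{I(\psi)})$.
Then $I(\epsilon\psi_0)\le2$. So \eqref{young} for $u=-\epsilon\psi_0$ and
\eqref{exp} give $\epsilon I(\psi)\le H(\psi)+C$.
Thus $I(\psi)\le C$, and Lemma \ref{lemma:exp} applies to $\psi_0$.
Since $\Vol Y\to\infty$, \eqref{env} shows that there is a contact point outside
$U$, and there $\psi\ge-1$. As $\psi_0\le C$, the mean of $\psi$ is bounded below.
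Consequently
\begin{align}\label{fup}
f\le G_1+2+\lambda\vp\le(\lambda+1)\vp-\psi+2\le C-\psi_0 .
\end{align}
By \eqref{exp} it follows that $\int_{\{f>1\}}e^{2f}\om_0^2\le C$.

Now we use Ko\l odziej's argument \cite{Ko}. Let $u$ be $\vp$ or $\psi_0$, and for
$a\ge1$ put $U_a=\{u<-a\}$ and $\mu(a)=\int_{U_a}\om_u^2$.
As $\om_u^2\le Ce^f\om_0^2$, we have $\mu(a)\le C(\Vol U_a)^{1/2}\le C/a$.
For the Monge--Amp\`ere capacity, we have the standard inequalities (see \cite{GZ})
$$
b^2\Capa U_{a+b}\le\mu(a)\quad(0<b\le1),\qquad
\Vol(U_a\cap B)\le C(\Capa U_a)^8,
$$
where $B$ is any of our coordinate balls. The second is a local statement, so its
constant is uniform. Also $\Vol(U_a\cap B)\le C\|u\|^4_{W^{1,2}(B)}$.
Taking the geometric mean of the last two bounds and summing over $B$, we get
$\Vol U_a\le C(\Capa U_a)^4$. Hence $\mu(a+b)\le Cb^{-4}\mu(a)^2$.
We start from a fixed $a$ for which $\mu(a)$ is small and iterate with $b=2^{-j}$.
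This gives $\mu(a+2)=0$, so $u\ge-C$.

Thus $|\vp|\le C$, and $f\le C$ by \eqref{fup}. At a minimum point of
$f+\lambda\vp$, \eqref{feq} gives $2e^{-f/2}\le\tr_\om\om_0\le C$.
So $f\ge-C$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K} (ii)]
The following two steps are those of Chen--Cheng \cite{CC}. We include them
because the constants must not depend on the volume of $Y$.

Put $\tau=\tr_{\om_0}\om=e^f\tr_\om\om_0\ge c$. We first bound $\tau$ in $L^q$ on
unit balls, for any large $q$. Let $\varrho$ be a smoothing of the distance from a
given point, with bounded Hessian. Put $h=qf+A\vp+\varrho$ and $v=\log\tau-f-h$.
The Aubin--Yau inequality $\Delta_\om\log\tau\ge\tau\inv\Delta f-C\tr_\om\om_0$ and
\eqref{feq} give, for large $A=A(q)$,
$$
\Delta_\om v\ge\frac{\Delta h}{q\tau}+\tr_\om\om_0-C .
$$
We integrate this against $e^{qv}\om^2$. The left-hand side gives
$-q\int e^{qv}|\partial v|_\om^2\om^2$.
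Since $e^f/\tau=e^{-v-h}$ and $|\partial v|^2\le\tau|\partial v|^2_\om$,
\begin{align*}
\int e^{qv}\frac{\Delta h}{\tau}\,\om^2
&=\int e^{(q-1)v-h}\big(|\partial h|^2
-(q-1)\,{\rm Re}\langle\partial v,\partial h\rangle\big)\om_0^2\\
&\ge-\frac{(q-1)^2}4\int e^{qv}|\partial v|_\om^2\,\om^2 .
\end{align*}
Hence $\int e^{qv}(\tr_\om\om_0-C)\,\om^2\le0$. By Lemma \ref{lemma:C0} this means
$\int\tau^{q+1}e^{-q\varrho}\le C\int\tau^qe^{-q\varrho}$.
As $\int e^{-q\varrho}$ is bounded for large $q$, the claim follows.

Next we work in a coordinate ball in $X(R_k)$, where $\om=(g_{i\ol j})$ is
scalar-flat. The function $\ell=\log\det(g_{i\ol j})$ is bounded, and satisfies
$\Delta_\om\ell=0$ and $\dd\ell=-\Ric(\om)$. We may now take $\tau=\sum g_{i\ol i}$.
With norms taken for $\om$, the Bochner formula and differentiation of $\ell$ give
\begin{align*}
\Delta_\om\big(e^{\ell/2}|\partial\ell|^2\big)
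&=e^{\ell/2}\big(|\nabla^{1,0}\partial\ell
+\tfrac12\partial\ell\otimes\partial\ell|^2+|\Ric(\om)|^2\big),\\
\Delta_\om\tau&\ge-\tau|\Ric(\om)| .
\end{align*}
So $u=e^{\ell/2}|\partial\ell|^2+\tau$ satisfies $\Delta_\om u\ge-C\tau u$.
It is locally bounded in $L^1$, by Caccioppoli's inequality for $\ell$.
For $b\ge1$ and a cutoff function $\chi$, we test the inequality with
$\chi^2u^{2b-1}$ and use the Euclidean embedding $W^{1,3/2}\subset L^{12/5}$.
This gives
$$
\|\chi u^b\|^2_{L^{12/5}}
\le C\|\tau\|_{L^3}\int|\partial(\chi u^b)|^2_\om\,\om^2
\le Cb^2\|\tau\|_{L^3}\|\tau\|_{L^{11}}
\big\|(\chi+|d\chi|)u^b\big\|^2_{L^{11/5}} .
$$
Moser's iteration now bounds $u$ on a smaller ball.
So $\om$ is uniformly equivalent to $\om_0$ on $X(R_k-1)$, and by (c) the same holds
for the original forms on all of $X_{p_k}$.
Moreover $\ell$ is uniformly Lipschitz. The $C^{2,\alpha}$ estimate for the
Monge--Amp\`ere equation \cite{W} and Schauder theory bound all derivatives of $\vp$
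on $X(R_k-2)$. A subsequence of $\vp$ therefore converges to a function on $X_p$ which
is in $L^2$ and has bounded derivatives of all orders. These derivatives tend to zero
at infinity, and the proof is complete.
\end{proof}

\section{Geometry of a twistor space with a fundamental divisor}\label{s:Z}

In this section $\pi:Z\to M=n\CP^2$ is the twistor space of a self-dual metric $g$ of
positive type, and $S\in|F|$ is real and irreducible.
By Pedersen--Poon \cite{PP94} (see also \cite[\S3]{Kr98}), $S$ is non-singular and is
obtained from $(Q,\sigma)$ by blowing up $n$ points over $\DD$, possibly infinitely
near, together with their conjugates. The twistor lines in $S$ are the fibers over
$|z|=1$. We write $X\subset S$ for the part over $\DD$.

\subsection{The K\"ahler metric and the period}

\begin{proposition}\label{prop:asym}
The projection $\pi$ maps $X$ diffeomorphically to the complement of a circle
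$\gamma\subset M$, and collapses each boundary fiber of $\ol X$ to a point of $\gamma$.
The conformal class of $g$ contains a scalar-flat K\"ahler metric $\om$ on $X$ with
$\om-\om_P=O(y)$.
\end{proposition}

\begin{proof}
We use the description of \cite{Pon92}. A real section defining $S$ corresponds to an
anti-self-dual 2-form $\beta$ which satisfies the twistor equation
$\nabla_V\beta=(V\wedge\xi)^-$, where $\xi$ is some vector field.
The divisor $S$ consists of the twistor lines over the zero set $\gamma$ of $\beta$
and the graphs of $\pm\beta/|\beta|$. We may assume that $X$ is the graph of
$\beta/|\beta|$. The metric $|\beta|^{-2}g$ is scalar-flat K\"ahler on $X$.

As $S$ is non-singular, $\xi\neq0$ on $\gamma$. So $\gamma$ is tangent to $\xi$, and
$\nabla\beta$ maps its normal spaces homothetically onto $\Lambda^-$.
Take Fermi coordinates $(x,r,\nu)$, $\nu\in S^2$, along an arc of $\gamma$.
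Then $|\beta|/r$ and $\beta/|\beta|$ extend smoothly to $r=0$, and $(x,r,\nu)$ are
coordinates on $\ol X$ up to the boundary.
In the coframe $dx/r,\,dr/r,\,d\nu$, the metric and the complex structure have
coefficients which are smooth up to $r=0$. There they are those of
$$
c(x)\big(r^{-2}(dx^2+dr^2)+|d\nu|^2\big)
$$
and of a product structure in which, say, $x+ir$ is holomorphic.
Write $z=z_0(x)+rz_1(x,\nu)+O(r^2)$. The Cauchy--Riemann equation gives
$z_1=iz_0'(x)$, which is not zero since $dz\ne0$ along the boundary.
So $z$ pulls back the hyperbolic metric to $r^{-2}(dx^2+dr^2)+O(r)$.
On each boundary fiber $w$ is conformal and commutes with the antipodal maps, so it is
an isometry. Hence $\om=c(x)\om_P+O(y)$.
All fibers have the same area, so $c$ is constant, and we rescale $\beta$ to make it
$1$.
\end{proof}

We call $S$ {\em simple} if each singular fiber of $z:S\to\CP^1$ has two components.
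A {\em framing} of $(Z,S)$ is a choice of points $(z_i,w_i)_{1\le i\le n}$ as in
Section \ref{s:S}, together with a real isomorphism from $S$ to the corresponding blowup
of $Q$ which takes the twistor lines in $S$ to the fibers over $|z|=1$.
Framings exist exactly when $S$ is simple. Those which give the same curves
$E_1,\dots,E_n$ on $S$ form one free orbit of $\ms G$.
The {\em period} of a framed pair is
$$
\Pi(Z,S)=\Big(z_i,\,w_i,\,\int_{E_i}\om\Big)_{1\le i\le n}\in\ms P_n .
$$
If $p=\Pi(Z,S)$, then $\om$ is an admissible scalar-flat form on $X_p$.

\subsection{Vanishing of the obstruction spaces}
Let $\Theta_{Z,S}$ be the sheaf of vector fields tangent to $S$. As in \cite{H15} we use
the exact sequences
\begin{align}\label{ses}
0\to\Theta_Z(-S)\to\Theta_{Z,S}\to\Theta_S\to0,\qquad
0\to\Theta_{Z,S}\to\Theta_Z\to K_S\inv\to0 .
\end{align}
Here $S$ need not be simple.

\begin{proposition}\label{prop:van}
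We have $H^2(\Theta_Z(-S))=H^2(\Theta_{Z,S})=H^2(\Theta_Z)=0$, and
$h^1(\Theta_{Z,S})=5n-6+h^0(\Theta_{Z,S})$.
\end{proposition}

\begin{proof}
We first show that a real function $u$ on $M$ in the kernel of the Paneitz operator is
constant. This operator is conformally invariant, and for the scalar-flat metric on $X$
the equation reads
$$
{\rm div}\,A=0,\qquad A=\nabla({\rm div}\nabla u)+2\Ric(\nabla u).
$$
The pull-back of $u$ to $S$ is smooth and $\sigma$-invariant, and is constant on the
fibers over $|z|=1$. So $u=u_0(\arg z)+y\,u_1(\arg z,w)+O(y^2)$, where $u_1$ is odd under
the antipodal map. In particular $du=O(y)$.
By Proposition \ref{prop:asym}, the normal component of $A$ along $\{y=\epsilon\}$ is
$\pm\epsilon(\Delta_{S^2}u_1-2u_1)+O(\epsilon^2)$.
The area of this hypersurface is $O(1/\epsilon)$ and the leading term is odd, so the flux
of $uA$ tends to zero with $\epsilon$.
We integrate $u\,{\rm div}A$ over $\{y>\epsilon\}$ and apply the Bochner formula.
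All other boundary terms are quadratic in the derivatives of $u$, so they are
$O(\epsilon)$. We conclude that $\bar\partial\,{\rm grad}^{1,0}u=0$, and $u$ is constant by
Lemma \ref{lemma:X} (i).

By Eastwood--Singer \cite{ES93}, when this kernel consists of the constants, the
Fr\"olicher spectral sequence of $Z$ degenerates at $E_1$.
Hence $h^1(\Omega_Z^1)\le b_2(Z)=n+1$.
The line bundle $F$ and the $n$ holomorphic line bundles coming from a basis of
$H^2(M,\mathbb Z)$ have independent Chern classes on $S$, because $S$ contains a twistor
line and $\pi|_S$ has degree two. So their classes form a basis of $H^1(\Omega^1_Z)$, and
the map $H^1(\Omega_Z^1)\to H^1(\Omega_Z^1|_S)$ is injective.
The bundle $\Omega^1_Z|_S$ is an extension of $\Omega_S^1$ by $K_S$, so it has no sections.
Thus $H^1(\Omega^1_Z(-S))=0$. Since $K_Z=\ms O(-2S)$, this space is dual to
$H^2(\Theta_Z(-S))$.

The other two vanishings follow from \eqref{ses}, as $H^2(\Theta_S)=H^2(K_S\inv)=0$.
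Restricting to twistor lines we see $H^0(\Omega_Z^1(-S))=0$, so $H^3(\Theta_{Z,S})=0$.
Finally $\chi(\Theta_{Z,S})=\chi(\Theta_Z)-\chi(K_S\inv)=(15-7n)-(9-2n)$.
\end{proof}

\subsection{Limits of framed twistor spaces}

\begin{proposition}\label{prop:closed}
The set of periods of framed pairs is closed in $\ms P_n$.
\end{proposition}

\proof
Let $(Z_k,S_k)$ have periods $p_k\to p$, and let $\om_k$ and $\gamma_k$ be the K\"ahler
metrics and the circles. By Proposition \ref{prop:K} we may assume $\om_k\to\om_\infty$.

We first choose metrics on $M$. Letting the volume tend to infinity in Lemma
\ref{lemma:gap}, we get $\|u\|_{L^2}\le C\|du\|_{L^2}$ for compactly supported functions on
$(X_p,\om_{0,p})$. By bounded geometry, $\|u\|_{L^4}\le C\|du\|_{L^2}$ also holds.
By Proposition \ref{prop:K} (ii) the same is true for $\om_k$, uniformly in $k$.
As $\gamma_k$ has capacity zero, conformal invariance gives
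\begin{align}\label{yamabe}
\|u\|^2_{L^4}\le C\int_M\big(6|du|^2+{\rm Scal}\cdot u^2\big),\qquad u\in C^\infty(M),
\end{align}
for every metric in the $k$-th conformal class.
Fix a non-zero smooth function $\eta\ge0$ with compact support on $X_p$.
By inverting the Yamabe operator of $M$, we obtain $h_k>0$ with
$-\Delta_{\om_k}h_k=\eta$ such that $g_k=h_k^2\om_k$ is a smooth metric on $M$.
By \eqref{yamabe}, $\|h_k\|_{L^4}$ is bounded, and hence so is the volume of $g_k$.
We may thus assume that $h_k$ converges smoothly on compact sets of $X_p$. The limit is
positive by the maximum principle.
The metrics $g_k$ are scalar-flat outside the support of $\eta$. So the signature and
Gauss--Bonnet formulas bound the $L^2$-norms of their curvatures.

Next we show that the curvatures are uniformly bounded. If not, we rescale at the points
of maximal curvature, which leave every compact set of $X_p$.
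By \eqref{yamabe} and the elliptic estimates of \cite{TV1}, a subsequence converges
smoothly to a complete non-compact manifold $N$. It is scalar-flat and self-dual but not
flat, it has $L^2$ curvature, and it satisfies the Euclidean Sobolev inequality.
By Tian--Viaclovsky \cite{TV1,TV2}, $N$ has finitely many ends, and each is ALE of any
order less than $2$.

In fact $N$ has only one end. Let $C_0\subset X_p$ be a large connected compact set.
Since $M$ is simply connected, different ends lead to different components of the
complement of a large domain of $N$ in $M$. If there were two ends, one of these components
would be disjoint from $C_0$. Take a function equal to $1$ on this component and along the
corresponding end, and cut it off in a fixed compact part of $N$.
It violates \eqref{yamabe} for large $k$.

Now $(\DD\times\CP^1,\om_P)$ is conformal to $S^4\setminus S^1$.
By Proposition \ref{prop:K} (ii), the coordinates $(z,w)$ therefore give $K$-quasiconformal
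embeddings of $M\setminus C_0$ into $S^4\setminus\{{\rm pt}\}=\RR^4$, with $K$ independent of
$k$. Here we use that $\gamma_k$ is removable for quasiconformal homeomorphisms
\cite[\S35]{V}. We restrict these embeddings to larger and larger domains of $N$, and
normalize them at two points by similarities. In the limit we obtain a quasiconformal
embedding $N\to\RR^4\subset S^4$ \cite[\S\S19, 21]{V}.
An ALE end has zero conformal capacity, so the complement of the image contains no
non-degenerate continuum. As $N$ has one end, this complement is a point.
Thus $N$ is homeomorphic to $\RR^4$, and its group at infinity is trivial.
The signature formula shows that the Weyl tensor of $N$ vanishes, and then the Gauss--Bonnet
formula shows that the Ricci tensor vanishes. This is a contradiction.

Hence the curvature and the volume of $g_k$ are bounded, and \eqref{yamabe} prevents collapse.
After passing to a subsequence and applying diffeomorphisms, $g_k$ converges smoothly to a
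self-dual metric $g$ on $M$, which is of positive type by \eqref{yamabe}.
The inclusions of $X_{p_k}$ converge to an open embedding $\iota:X_p\to M$.
Write $\om_k=|\beta_k|^{-2}g_k$, so that $|\beta_k|=h_k$.
By elliptic estimates, $h_k$ is uniformly bounded on $X(R)$ for any fixed $R$. Since it is
harmonic outside the support of $\eta$ and tends to zero at infinity, it is uniformly bounded
everywhere. The twistor equation is overdetermined elliptic. So we may assume that $\beta_k$
converges to a solution $\beta$, with $\iota^*(|\beta|^{-2}g)=\om_\infty$.

Let $S$ be the real fundamental divisor defined by $\beta$. It is either irreducible or a sum
$D+\ol D$ of two divisors of degree one. Accordingly, the zero set of $\beta$ is a circle or a
finite set, and its complement is connected. Since $\om_\infty$ is complete, $\iota$ identifies
$X_p$ with the whole graph of $\beta/|\beta|$, holomorphically and isometrically.
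If $S$ were reducible, $X_p$ would be Zariski open in $D$ or $\ol D$. This is impossible since
$z$ is a bounded holomorphic function. So $S$ is irreducible, and its half is isomorphic to
$X_p$. Hence $S$ is simple, and we can choose a framing for which this isomorphism has the form
$(z,w)\mapsto(z,A(z)w)$ with $A:\DD\to SL_2(\CC)$ holomorphic.
The form $\om_\infty$ is asymptotic to $\om_P$ in both coordinate systems.
So the subharmonic function $\tr(A^*A)\ge2$ tends to $2$ at $\partial\DD$.
Thus $A$ is a constant unitary matrix, and after a rotation of the framing we have
$\Pi(Z,S)=p$.
\endproof

\section{Existence of the twistor spaces and structure of the moduli spaces}

\subsection{Existence and uniqueness}
We can now prove that the twistor spaces are classified by their periods.

\begin{theorem}\label{thm:1}
Let $n\ge1$. For every $p\in\ms P_n$ there is a twistor space $Z_p$ of positive type on $n\CP^2$
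which contains $S_p$ as a framed fundamental divisor with period $p$.
It is unique up to an isomorphism of framed twistor spaces, and locally on $\ms P_n$ these
twistor spaces form a smooth family.
\end{theorem}

\begin{proof}
Suppose that two framed pairs have the period $p$. By Proposition \ref{prop:K} (i), they induce
the same metric on $X_p$. By Proposition \ref{prop:asym}, the identity of $\ol X_p$ then
descends to a homeomorphism of the two 4-manifolds which is conformal outside a circle.
It is $1$-quasiconformal, and hence is a smooth conformal map \cite{LF}.
Its lift to the twistor spaces is the required isomorphism.

Next we show that the period map is a submersion. Let $(Z,S)$ be a framed pair with period $p$,
and put $h=h^0(\Theta_{Z,S})$. By Proposition \ref{prop:van}, the Kuranishi space of the pair is
smooth. The fibers over its real locus $B$ are twistor spaces of positive type with simple
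fundamental divisors; see \cite{DF89,C91}.
The framings which extend the given choice of $E_1,\dots,E_n$ form a principal $\ms G$-bundle
$\ms B\to B$, and $\dim\ms B=5n+h$. We have a smooth map $\Pi:\ms B\to\ms P_n$.
Its first part $\ms B\to(\DD\times\CP^1)^n$ is a submersion. Indeed
$H^1(\Theta_{Z,S})\to H^1(\Theta_S)$ is surjective by Proposition \ref{prop:van}, and the real
part of $H^1(\Theta_S)$ is the space of displacements of the $n$ points modulo the Lie algebra of
$\ms G$.

Hence any vector in $\ker d\Pi$ is tangent to a path $(Z_t,S_t)$ along which the points
$(z_i,w_i)$ do not move. The metrics $\om_t$ are then defined on the fixed surface $X_p$.
Their derivative $\dot\om$ at $t=0$ is $O(y)$, since the construction in Proposition
\ref{prop:asym} is smooth in $t$. It has integral zero over all compact curves.
So $\dot\om=\dd u$ with $u=O(y^{3/4})$ by Lemma \ref{lemma:X}.
The linearization of $s(\om_t)=0$ is $\ms D^*\ms Du=0$, where
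$\ms D=\bar\partial\,{\rm grad}^{1,0}$. All derivatives of $u$ are in $L^2$, so integration by
parts gives $\ms Du=0$. Thus $\dot\om=0$ by Lemma \ref{lemma:X} (i).

Let $g_t$ be the corresponding smooth family of metrics on $M$. The derivative of the projections
$\pi_t:\ol X_p\to M$ is a bounded vector field $V$ on $M\setminus\gamma$, and the trace-free part of
$\dot g+\ms L_Vg$ vanishes there. As $\gamma$ has codimension three, this equation holds on $M$ in
the sense of distributions, and so $V$ is smooth by ellipticity.
After pulling back by the flow of $V$, the conformal class and the divisor are constant to first
order. So our vector projects to zero in $TB$.
Therefore $\ker d\Pi$ is the Lie algebra of the stabilizer of $p$ in $\ms G$.
By the uniqueness already proved, every element of this stabilizer is induced by a real
automorphism of $(Z,S)$. Hence $\dim\ker d\Pi\le h$, and $\Pi$ is a submersion.
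In particular the set of periods is open, and local sections of $\Pi$ give the smooth families in
the statement.

It remains to find one framed pair. Let $(Z,S)$ be any pair as in Section \ref{s:Z}.
Moving the $n$ blown-up points over $\DD$ into distinct fibers gives arbitrarily small real
deformations of $S$ which are simple. By Proposition \ref{prop:van}, the map from the Kuranishi
space of $(Z,S)$ to that of $S$ is a submersion compatible with the real structures. Therefore
\begin{align}\label{dense}
\text{every such pair has arbitrarily small deformations with $S$ simple.}
\end{align}
This applies to a LeBrun twistor space \cite{LB91} with a general real member of $|F|$.
So the set of periods is non-empty and open, and it is closed by Proposition \ref{prop:closed}.
Since $\ms P_n$ is connected, the theorem follows.
\end{proof}

\subsection{Connectedness of the moduli spaces}

\begin{theorem}\label{thm:2}
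\begin{enumerate}
\item[\em (i)] Let $n\ge1$, and let $Z$ be a twistor space of positive type on $n\CP^2$ having an
irreducible fundamental divisor. Then $H^2(\Theta_Z)=0$. Moreover $Z$ is a limit of twistor spaces
$Z_p$, and it is joined to a LeBrun twistor space by a path of twistor spaces of positive type.
\item[\em (ii)] If $n\le4$, this applies to every twistor space of positive type on $n\CP^2$.
In particular $\ms M_3$ and $\ms M_4$ are path-connected.
\end{enumerate}
\end{theorem}

\begin{proof}
Irreducible members form a Zariski open subset of $|F|$, and real members are Zariski dense.
So $Z$ has a real irreducible member. Then (i) follows from Proposition \ref{prop:van},
\eqref{dense}, Theorem \ref{thm:1} and the connectedness of $\ms P_n$. The same argument joins any
two such twistor spaces to each other.

If $n\le4$, the Riemann--Roch formula and Hitchin's vanishing theorem \cite{Hi80} give
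$h^0(F)\ge10-2n\ge2$. Then $|F|$ has an irreducible member; see \cite[\S3]{HK}.
Indeed, otherwise a divisor $D$ of degree one would move in a pencil. The sums of members of $|D|$
and $|\ol D|$ would then show that the image of $Z$ under $|F|$ has dimension at least two, and
Bertini's theorem gives a contradiction. This proves (ii).
\end{proof}

\begin{remark}{\em
By Theorem \ref{thm:1}, the framed twistor spaces containing a fixed simple surface are
parametrized by the open cube $(0,4\pi)^n$. This is the global counterpart of the count
$h^1(\Theta_Z(-S))=n$ in \cite[\S5.2]{H15}. The vanishing of $H^2(\Theta_Z(-S))$, which was available
there only near a Joyce metric, always holds by Proposition \ref{prop:van}.
For $n=3,4$, the quotient $\ms P_n/\ms G$ has dimension $5n-6$ and maps onto a dense open subset of
$\ms M_n$. A general fiber has the dimension $9-2n$ of $|F|$, in agreement with
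$\dim\ms M_n=7n-15$.
}\end{remark}

\end{document}
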